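# The non-abelian Hodge locus is algebraic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Simpson's conjecture that, in an algebraic family, the integral local systems of fixed rank which underlie a polarized variation of Hodge structure form an algebraic variety. We also answer Deligne's question on finiteness of monodromy in families. Both statements were known for ℚ-anisotropic monodromy, by work of Engel and Tayou.

## 1. Introduction

Toledo [T] studies the energy of a harmonic map as a function of the complex structure of its source. His motivation, due to Gromov, is to control the fibres of an algebraic family on which the energy attains its Wirtinger bound. For a linear representation, this bound is attained exactly when the representation underlies a polarized complex variation of Hodge structure (a *VHS*); see Lemma 2.1. We determine the global structure of this locus for integral representations.

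A *good family* X→S over a complex variety is the complement of a relative simple normal crossings divisor in a smooth projective family with connected fibres. Consider the pairs (s,[V]), where V is a semisimple complex local system of rank r on X_s that admits a ℤ-lattice. They form a covering space of S^an. The *non-abelian Hodge locus* NL_r(X/S) is the subset where V underlies a VHS.

**Theorem A.** *NL_r(X/S) is a closed analytic subset, and it is the analytification of an algebraic variety finite over S. If X→S is projective, its maps to the relative de Rham and Dolbeault moduli spaces are algebraic.*

The projective case is Simpson's Conjecture 12.3 in [Si], the non-abelian analogue of the Cattani–Deligne–Kaplan theorem [CDK]. The next theorem answers Deligne's Question 3.13 in [D].

**Theorem B.** *Let X→S be a topologically locally trivial algebraic family of smooth connected quasi-projective varieties, with S connected. Up to conjugacy and the action of π₁(S), only finitely many representations of the fundamental group of the fibre in GL_r(ℤ) underlie a VHS on some fibre.*

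**Corollary C.** *Fix g, n, r with 2g−2+n>0.*

1. *Only finitely many mapping class group orbits of integral rank r local systems underlie a VHS on some n-punctured curve of genus g. The number on any one curve is bounded in terms of g, n, r.*
2. *On a Zariski dense open subset of 𝓜_{g,n}, every integral local system of rank less than 2√(g+1) that underlies a VHS has finite monodromy.*

**Previous results.** Deligne [D] proved finiteness on a single variety. Simpson [Si] proved that, for projective families, NL_r is analytic and proper over S, and hence algebraic when S is projective. Esnault and Kerz [EK] extended his analytic theory to good families. The best general result is due to Engel and Tayou [ET], who proved Theorems A and B for ℚ-anisotropic monodromy. In that case the period maps have compact targets. Hu and Zuo [HZ] study rank two real local systems. Landesman and Litt [LL] proved Corollary C(2) for analytically very general curves.

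**Method.** The main task is to bound monodromy on a degenerating sequence of curves. We group the necks by order of magnitude of their length and add one group at a time. An energy identity shows that the composition factors on the subsurfaces already treated are VHS on very nearby curves. The trace along loops crossing the next necks is then a vector in a fixed variation of mixed Hodge structure. Integrality forces it to be a Hodge class of bounded norm, and the abelian theory applies.

## 2. Tools

### Conventions and quoted results

We work with sequences, suppress their index, and fix a non-principal ultrafilter. Statements hold for almost all indices, and limits are ultralimits. Thus a bounded sequence of integers is *constant*. We write a≲b for a=O(b), and a≍b for a≲b≲a. All ranks are bounded. A nilpotent operator on a Hermitian space is *stable* if it is bounded and its limit has the same Jordan type.

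A *chart* is a punctured polydisc (Δ*)ⁿ with a sequence of points q→0. Variations on charts have unipotent monodromy and are trivialized on the sector 0≤arg q_l<2π. Put y_l=−log|q_l|/2π and y_*=max y_l, with y_*=1 if n=0.

We use the standard theory of degenerations and of admissible variations [Sch, Z, SZ, K, Sa], and the following results.

* **(H1)** [D] On a smooth quasi-projective variety, the local system of a VHS is semisimple. Each irreducible factor carries a VHS, unique up to shift. Global flat sections have constant Hodge norm.
* **(H2)** [CKS] For a VHS of weight m on a chart, the Hodge norm and a fixed norm differ by at most a power of y_*. Suppose y₁=y_*, and centre W(N₁) at 0. The norm induced on gr_l^{W(N₁)} is ≍y₁^{l/2} times the Hodge norm of the limit variation there, which has weight m+l.
* **(H3)** [CDK, Thm. 2.16] In a polarized integral variation of weight 0 on a chart, an integral vector of bounded Hodge norm at angle at most e^{−cy_*} from F⁰ is constant.
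* **(H4)** [BP, Cor. 2.34] For an admissible integral variation of mixed Hodge structure on a chart, the sl₂-splitting of the weight filtration is bounded on the sector. This splitting is functorial for real mixed Hodge structures.
* **(H5)** [BPS, Thm. 1] For such a variation, each component of the locus of integral Hodge classes extends to an analytic space finite over Δⁿ.
* **(H6)** [EK, Thm. 1.1, Rem. 1.2] Consider a good family over a smooth quasi-projective base, whose fibres are hyperbolic curves or whose base is an Artin neighbourhood. A VHS on a fibre, with integral monodromy and finite orbit under π₁ of the base, extends to a VHS on the total space after finite étale base change. Also, an integral local system underlies a VHS if its restriction to a complete intersection curve transverse to the boundary does.

### Filtered bundles on curves

A *filtered flat bundle* on a punctured curve has unipotent local monodromy and a Griffiths transverse filtration V=F⁰⊃F¹⊃⋯ of its Deligne extension by holomorphic subbundles. Put d(F)=Σ_{p≥1} deg F^p.

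Near a puncture write z=e^{2πiζ}, call y=Im ζ the *height*, and use the metric |dζ|². In a flat frame the filtration is e^{ζN}F(z). We call F(z) its expression in the *Deligne frame*.

For any Hermitian metric h, let V=⊕V^p be the orthogonal splitting of F. Let H act by p on V^p, and put Q_h=h((−1)^H·,·). Then h is the Hodge metric of a VHS exactly when ∇Q_h=0.

**Lemma 2.1 (Wirtinger identity).** *If |∇h|=O(1/y) at the punctures, then*

$$\int|\nabla h|^2=16\pi\,d(F)+\int|\nabla Q_h|^2 .$$

*The Higgs field θ of F satisfies |θ|≲|∇h|+|∇Q_h|.*

*Proof.* Write ∇=θ+∇₀+∇₁+⋯, where ∇_k raises p by k. The components of ∇h and ∇Q_h have equal norms, except in degrees ±1. There they are ∇₁+θ* and ∇₁−θ* respectively, together with adjoints. This proves the bound on θ and gives

|∇h|²−|∇Q_h|²=8 Re⟨∇₁,θ*⟩.

Flatness gives tr(H∇₀²)=tr(θ∧∇₁). So this difference, as a density, is 16πκ, where κ=Re (i/2π)tr(H∇₀²).

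The form κ differs from the Chern form of ⊗_{p≥1} det F^p by the differential of a 1-form of size O(|∇h|). Let s be a holomorphic frame of this line bundle on discs about the punctures. Let ψ be a cutoff equal to 1 outside the discs and 0 near the punctures. Stokes' theorem gives

$$d(F)-\int\psi\kappa=\int d\psi\wedge\big(c\,d^c\log|s|+O(|\nabla h|)\big) \tag{2.1}$$

for a universal constant c. Let ψ fall from 1 to 0 on R≤y≤2R. Since log|s|=O(log R) there, another integration by parts shows that the right side tends to 0. ∎

**Lemma 2.2.** *Suppose that on the cylinder R/2≤y≤3R/2 the monodromy is unipotent, |∇h|≤C/R, and ∫|∇Q_h|²≤δ. Then ‖N‖≲1/R. If δ and 1/R are small in terms of C and r, then in the Deligne frame |dF|_h≲e^{−cR} at height R.*

*Proof.* A unipotent matrix with singular values 1+O(ε) is 1+O(ε). Indeed, the singular values have product 1, so the squared Hilbert–Schmidt norm is r+O(ε²); now triangularize unitarily. This bounds N.

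The metrics on the cylinder are therefore uniformly equivalent in the Deligne frame. By Lemma 2.1, F is a holomorphic map to a flag manifold with energy O(δ+1/R). Apply exponential decay on cylinders of small energy [MS, Lemmas 4.3.1, 4.7.3]. ∎

**Lemma 2.3.** *Let (N,Q,F)→(N̂,Q̂,F̂). Assume that Q and Q̂ are nondegenerate Hermitian forms, that N is Q-skew and stable, and that NF^p⊂F^{p−1}. Suppose Q̂ polarizes e^{ζN̂}F̂ for large y. Given C,c>0, there is a constant y₀ such that Q polarizes e^{ζN}F′ whenever y≥y₀ and dist(F′,F)≤Ce^{−cy}.*

*Proof.* Orbits of U(Q̂) are open in the real points of a complex adjoint orbit. So after a change of basis tending to 1, we have (N,Q)=(N̂,Q̂).

The morphism ad N of the limit mixed Hodge structure is strict. Hence ker(ad N) surjects onto the Zariski tangent space at F̂ of the variety {F : NF^p⊂F^{p−1}}. It follows that F=gF̂, where g→1 commutes with N.

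Along the nilpotent orbit, the Hodge norm is bounded on ker(ad N), and it grows polynomially on all endomorphisms. So e^{ζN}F′ is as close as we wish to e^{ζN}F̂ in the Hodge metric. ∎

### Two further lemmas

**Lemma 2.4.** *In a polarized integral variation of weight m on a chart, let v≠0 be integral and at angle at most e^{−cy_*} from F⁰ (at angle o(1) if n=0). Then m≥0 and ‖v‖²≳y_*^{−m}.*

*Proof.* The real vector v is close to both F⁰ and its conjugate. These are orthogonal if m<0, so m≥0.

Induct on n, the case n=0 being clear. We may assume ‖v‖≤1 and y₁=y_*. Take l minimal with v∈W_l(N₁), and let v′≠0 be the class of v in gr_l. Setting q₁=0 in the Deligne frame changes F by O(e^{−2πy_*}), and all other losses are polynomial in y_*. So v′ satisfies the hypothesis in the limit variation of weight m+l. By induction, m+l≥0 and ‖v′‖²≳y_*^{−m−l}. Now use (H2). ∎

Fix a sequence L→∞. Call a number *moderate* if it is at most e^{εL} in absolute value for every ε>0. Call it *negligible* if it is at most e^{−cL} for some c>0.

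**Lemma 2.5.** *The ultrapower of ℝ has an elementary ℝ_an-substructure **k**⊃ℝ, consisting of moderate numbers and closed under log, such that every moderate x differs negligibly from a unique x°∈**k**.*

*Proof.* We adapt an argument of [DMM]. Let v be the natural valuation. By [DMM, §3], adjoining an element z to a substructure **k** either preserves the value group or adjoins ℚ·v(z−β) for some β∈**k**. Whether a substructure consists of moderate numbers depends only on its value group. It is closed under log once it contains the logarithms of elements whose values span that group.

Take **k** maximal among moderate substructures closed under log. Then every z∉**k** enlarges the value group.

Suppose z₀>0 is infinite and moderate and has a new value. Given such a z_n, the number log z_n is not within O(1) of any β∈**k**, since otherwise **k**⟨e^β⟩ would contradict maximality. So some z_{n+1}=|log z_n−β_n|, with β_n∈**k**, is infinite and has a new value. Necessarily z_{n+1}≲log z_n.

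The values v(z_n) are independent modulo v(**k**^×): taking the logarithm of a relation with first term z_n would give v(z_{n+1})∈v(**k**^×). Thus **k**⟨z₀,z₁,…⟩ contradicts maximality.

Hence a moderate number with a new value is negligible. Apply this to x−β. Uniqueness holds because nonzero elements of **k** have moderate inverses. ∎

The map x↦x° is a ring homomorphism fixing ℝ. It extends to complex numbers, with values in the algebraically closed field **k**_ℂ, and to flags. If t=e^{2πiτ} with Re τ bounded and Im τ=o(L), then t°=e^{2πiτ°}.

## 3. The main proposition

Call a character *level three* if it comes from a representation into the kernel of GL_r(ℤ)→GL_r(ℤ/3). Let 𝓜 be a fine moduli space of n-pointed genus g curves with level structure. Let 𝒩_{g,n}→𝓜 be the space of level three characters that underlie a VHS on the punctured curve.

**Theorem 3.1.** *𝒩_{g,n} is an algebraic variety finite over 𝓜.*

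We prove this by induction on 3g−3+n, finishing in §10.

**Plumbing.** Let 𝒞 be the plumbing family of a stable pointed curve, with coordinates u=(t,s). Near a node e its equation is zz′=t_e. Write t_e=e^{2πiτ_e} with 0≤Re τ_e<1. This choice marks the smooth fibres.

Each punctured smooth fibre consists of a core of bounded geometry, cusps, and necks of length Im τ_e. We use the metric |dζ|² on cusps and necks, and y denotes distance to the core.

Let ℛ be the variety of representations that are unipotent around necks and cusps. For η∈ℛ and a complex vector σ, let η^σ be the twist obtained by inserting e^{σ_eN_e} at each crossing of the neck e. Integral σ give Dehn multitwists. For a character χ, the set K(χ)={σ : χ^σ=χ} is a Zariski closed subgroup, hence a linear subspace.

There is a holomorphic bundle 𝒱 on 𝒞×ℛ with relative logarithmic connection. To construct it, glue Deligne frames across the necks by the constant matrices with which η glues flat frames. On a smooth fibre, 𝒱_{u,η} is the Deligne extension of η^{−τ}. This fixes the sign of the twist.

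**The sequence.** Take smooth fibres C with u→0. On each take a VHS (V,F,Q,h) with level three monodromy ρ and Hodge indices in [0,r]. The Schwarz lemma for period maps gives

$$|\nabla h|\lesssim 1/(1+y). \tag{3.1}$$

It also bounds all derivatives of h in normalized flat frames on discs of fixed size. The monodromy around necks and cusps is quasi-unipotent by (3.1) and Kronecker's theorem. It is therefore unipotent, by the level condition.

Group the necks into classes of comparable length. Choose scales 1=T₀, T₁,…,T_m with T_j=o(T_{j+1}), so that the necks of class j have length ≍T_j and at least 10T_j.

A *j-cluster* Σ is obtained by setting t_e=0 for the necks of class greater than j, deleting the nodes, and taking a connected component. Let Σ(R) be Σ with its cusps truncated at height R. For j<m, Σ(5T_{j+1}) is a subsurface of C. The only m-cluster is C.

**Path spaces.** Let A_{xx′}⊂Hom(V_x,V_{x′}) be the span of the parallel transports along paths in Σ. Let I_{xx′} be the part that acts as zero on the composition factors V_α of V|Σ. Then

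$$\bar A_{xx'}:=A_{xx'}/I_{xx'}=\bigoplus_\alpha \operatorname{Hom}(V_{\alpha,x},V_{\alpha,x'}),$$

with one summand for each isomorphism class.

A smooth section φ of End V on Σ(2T) is *T-admissible* if

$$\sup|\nabla\varphi|\lesssim1,\qquad \int|\nabla\varphi|^2\lesssim 1/T .$$

Let V_φ be V⊕V with the metric h⊕h and the flat connection ∇+ω, where ω has the single upper right block ∇φ. An element a∈A_{xx′} acts on V_φ. We write ‖a‖_φ for its operator norm there, so that

$$\|a\|_\varphi\asymp\|a\|+\|a\varphi_x-\varphi_{x'}a\|. \tag{3.2}$$

**Proposition 3.2.** *For every j-cluster Σ, with T=T_j, the following hold.*

**(B)** *The character χ of V|Σ is constant, and the vector τ of the necks of Σ lies in K(χ)+O(1).*

**(R)** *Let φ be T-admissible. Let x be at height T on a cusp with monodromy logarithm N. For k≥0, put d=dim N^kĀ_{xx}. There are a₁,…,a_d,b₁,…,b_d∈A_{xx}, bounded for ‖·‖_φ, such that*

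$$\big|\det\big(\operatorname{tr}((TN)^ka_\mu b_\nu)\big)\big|\gtrsim1 .$$

For j=0 there are no necks, and fixed loops have bounded transport in V_φ. Finitely many traces determine the character [Pr], and they are bounded integers. This gives (B). For (R), choose the a_μ and b_ν among fixed loops spanning Ā. The determinant is then a nonzero constant.

In §§4–9 we assume the proposition for some j<m and prove it for j+1. We write **T=T_j** and **L=T_{j+1}**.

## 4. Bounded lifts

**Lemma 4.1.** *Let Σ be a cluster whose necks have length O(R), and let φ be R-admissible.*

1. *Along a part of a cusp or neck where y≍R, transport in V_φ is bounded and ‖N‖_φ≲1/R.*
2. *Let U be a flat subbundle of a sum of copies of V_φ, or of its dual. On Σ(R), its second fundamental form has L² norm O(R^{−1/2}). Transport between any two points of Σ(R), along a path of bounded topological complexity, changes volumes in U by a bounded factor.*

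*Proof.* (1) The derivative of the metric is O(1/R+|ω|). By Cauchy–Schwarz, its integral is O(1) along some longitudinal line and O(1/R) along some circle. It is O(1) along every circle. Bound N as in Lemma 2.2.

(2) Write the unperturbed connection as D+Ψ, with D unitary and Ψ=θ+θ*. The Hodge metric is harmonic, so D*Ψ=0. Let π be the orthogonal projection onto U, and put b=(1−π)Ψπ. Flatness of U gives

(1−π)(Dπ)π=−b−(1−π)ωπ.

Hence ⟨Ψ,Dπ⟩=−2|b|²+O(|b||ω|). Since θ=[θ,H], we also have tr(πθ)=tr([π,θ]H), and therefore |tr(πΨ)|≲|b|.

Test D*Ψ=0 against ψ²π, where ψ cuts off the cusps between heights R and 2R. This yields

∫ψ²|b|²≲∫|dψ|²+∫|ω|²≲1/R.

The second fundamental form and the logarithmic derivative of the volume are both O(|b|+|ω|). They are bounded pointwise, so we can integrate as in (1). ∎

From now on Σ is a j-cluster. Choose any subquotient of V in each isomorphism class α, with its induced metric h_α. Give Ā the resulting operator norm.

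**Lemma 4.2.** *Let T≤R≤L, let φ be R-admissible, and let x,x′∈Σ(R). Every ā∈Ā_{xx′} has a lift a with ‖a‖_φ≲‖ā‖.*

*Proof.* First let x=x′ be the point in (R), and take k=0. The ā_μ form a basis of Ā. The coordinates of ā are determined by the numbers tr(ā b̄_ν), through a matrix with bounded inverse. This proves the lemma at that point.

At every pair of points, the quotient norm on A/I dominates the operator norm on Ā. So it suffices to bound the ratio of their volume forms. Apply Lemma 4.1(2) to A, to I, and to the subbundles of V defining the V_α, moving one endpoint at a time. ∎

## 5. A nearby complete curve

The filtration F is defined only on a truncation of Σ. We now replace it by a filtration on a complete punctured curve. Apply Lemma 2.5 with the scale L, using the same **k** for all j-clusters. "Polynomial" will mean L^{O(1)}.

Choose a composition series of V|Σ. By (3.1), fixed loops have polynomial transport. By (B), we can choose a basis at a point of the core in which ρ|Σ is block triangular with constant diagonal blocks. Fixed loops span each End V_α. So, lifting the factors orthogonally and scaling each suitably, we may assume that this basis and its dual have polynomial norm.

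Let u be the plumbing coordinates of Σ. Let Σ° be the marked curve with coordinates u°, and let V° be the flat bundle on it with monodromy ρ°. It has the same composition factors as V|Σ.

By Lemma 2.2, each cusp e has a flag F_e such that, in the Deligne frame,

$$\operatorname{dist}(F(z),F_e)\le L^{O(1)}e^{-cy}\qquad(y\le5L). \tag{5.1}$$

**Proposition 5.1.** *V° is a filtered flat bundle for a filtration F° with F°(0)=(F_e)° at each puncture. One can identify (Σ°(3L),V°) with (Σ(3L),V) so that the composition factors correspond exactly, and the complex structures, connections and filtrations differ negligibly, together with their derivatives.*

*Proof.* The connected group K(χ) preserves the class of each V_α. The matrices that conjugate a twist by σ∈K(χ) back to V_α are polynomial when σ is, again because fixed loops span End V_α. By (B), and after rescaling the blocks, ρ^τ is therefore conjugate by a polynomial matrix to a *bounded* η∈ℛ.

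Thus V=𝒱_{u,η} and V°=𝒱_{u°,η°} are negligibly close members of a fixed holomorphic family. This gives the identification. A negligible correction makes it exact on the composition factors. The metric h is polynomially equivalent to a fixed metric on 𝒱.

Modify F to equal F_e beyond height 4L+1, interpolating from height 4L. Projection of ∂̄ makes the resulting smooth subbundles into holomorphic bundles E^p on the compactified curve, of ranks r_p. Their degrees are bounded, by Chern–Weil theory, (3.1) and (5.1).

Fix a relatively ample divisor D in the core and a large constant ℓ. A holomorphic section of E^p(ℓD) has negligible ∂̄ as a section of 𝒱(ℓD), relative to its sup norm. Remove this error by a Cauchy transform on fixed discs about the punctures. The remaining Cousin problem has a uniformly bounded solution, since H¹(𝒱(ℓD)) vanishes on the limit fibre.

By Riemann–Roch we obtain subspaces S^p⊂H⁰(𝒱_{u,η}(ℓD)) of dimension at least ℓr_p deg D−O(1). Their unit sections lie negligibly close to E^p.

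Reduce S^p to a **k**-rational subspace of H⁰(𝒱_{u°,η°}(ℓD)). Let F°^p⊂V° be the saturated subsheaf it generates after untwisting. A **k**-rational section that is negligible on a fixed disc is zero. Applied to wedges of r_p+1 sections, this shows that rank F°^p≤r_p. A subsheaf of smaller rank has at most ℓ(r_p−1)deg D+O(1) sections after twisting, so the rank is r_p.

Choose r_p **k**-rational sections with nonzero wedge. By the Łojasiewicz inequality over **k**, this wedge has norm at least e^{−o(L)}dist(·,Z₀)^C, for a finite **k**-rational set Z₀ containing the punctures. So, for small ε>0, F° and F are negligibly close outside the discs of radius e^{−εL} about Z₀.

Being defined over **k**, F° has a moderate Lipschitz constant. Together with (3.1) at interior points and (5.1) at punctures, this extends the closeness over those discs and gives F°(0)=(F_e)°. Interior estimates give closeness of derivatives.

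Finally, nestedness and Griffiths transversality are **k**-rational equations. They hold up to negligible error, so they hold exactly. ∎

## 6. The composition factors are variations of Hodge structure

Let F_α be the saturation of the filtration induced by F° on a composition factor V_α.

**Proposition 6.1.** *No saturation is needed. Each (V_α,F_α) is a VHS on Σ°, and its Hodge metric, suitably scaled, is ≍h_α on Σ(L).*

*Proof.* **Step 1: the energy defect is small.** Transfer h to V° over Σ°(3L). We extend it over the cusps with |∇h|≲1/y. To do so, split the filtration ker N^l orthogonally, scale the norm on its l-th piece by (y/L)^l in the Deligne frame, and interpolate on 2L≤y≤3L.

On Σ(2L), the tensor ∇Q_h formed with F° is negligible. Beyond height L, the energy of h is O(1/L). Apply (2.1) with a cutoff on L≤y≤2L. There F° is almost constant in the Deligne frame, so |d log|s||≲1/L. We obtain

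∫|∇h|²−16π d(F°)≲1/L.

Let β be the off-diagonal part of ∇ in the orthogonal splitting of the composition series. Put Q_α=Q_{h_α}, formed with F_α. Apply Lemma 2.1 to every factor, counted with multiplicity:

$$\sum_\alpha\int|\nabla Q_\alpha|^2+2\int|\beta|^2+16\pi\Big(\sum_\alpha d(F_\alpha)-d(F^\circ)\Big)\lesssim\frac1L. \tag{6.1}$$

The bracket is a nonnegative integer, so it vanishes. This proves the first assertion.

By Lemma 2.1 and (6.1), F_α has small energy on small discs. The mean value inequality [MS, Lemma 4.3.1] and Cauchy estimates bound its derivatives. Hence ∇Q_α and β have bounded derivatives on Σ(2L). By (6.1), they tend to 0 uniformly there.

**Step 2: Q_α is close to a flat form.** The form Q identifies V, flatly and isometrically, with its conjugate dual V^†. So V_α^† is also a subquotient of V. Regard Q_α as a map V_α→V_α^†. Extend it by zero, using the orthogonal splittings, to a section φ of End V. Then sup|∇φ|=o(1) and ∫|∇φ|²≲1/L.

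Let T≤R=o(L). For some λ→∞, the section λφ is R-admissible. Apply Lemma 4.2, and take the block from V_α to V_α^† in (3.2). For bounded ā∈Ā_{xx′} and x,x′∈Σ(R), we get

$$Q_{\alpha,x'}\,\bar a|_{V_\alpha}=\bar a|_{V_\alpha^\dagger}\,Q_{\alpha,x}+o(1).$$

Taking ā to be the central idempotent of α shows that V_α≅V_α^†. So V_α has a flat Hermitian form Q′.

By Lemma 4.2, the subquotients V_α and V_α^† give equivalent norms on this summand of Ā. Thus Q′ can be scaled to be bounded on Σ(R), with bounded inverse. The last display now says that Q′^{−1}Q_α almost intertwines all bounded maps V_{α,x}→V_{α,x′}. It is therefore a single scalar up to o(1). After a real rescaling,

$$Q'=Q_\alpha+o(1)\quad\text{on }\Sigma(R),\text{ for every }R=o(L). \tag{6.2}$$

In particular, Q′ polarizes F_α on these regions, with Hodge metric (1+o(1))h_α.

**Step 3: the ends of the cusps.** Use an orthonormal frame at height T and the coordinate ζ/T. By (R), the operator TN is stable on V_α: no power of it loses rank in the limit.

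By Lemma 2.2 and (6.1), F_α(z)=F_α(0)+O(e^{−cy}) for y≥T. By (6.2), the rescaled maps converge to a period map on a half-plane. If T→∞, this limit is a nilpotent orbit. If T=1, Schmid's theorem supplies its nilpotent orbit. Lemma 2.3 shows that Q′ polarizes F_α above height y₀T. With (6.2), it does so everywhere.

Since (6.2) holds for every R=o(L), the two metrics are uniformly equivalent on Σ(εL) for some ε>0. Both satisfy (3.1), so they are equivalent on Σ(L). ∎

## 7. The variation of paths

By Proposition 6.1, (Σ°,χ) lies in some 𝒩_{g′,n′} with 3g′−3+n′<3g−3+n. By induction this space is algebraic. Let Z be the smallest closed subvariety containing almost all terms of the sequence. Shrink Z to be smooth and affine. By (H6), after a finite étale cover, the VHS on the semisimplification of V|Σ extends to the universal punctured curve 𝒳→Z.

Compactify Z with normal crossings, so that the map to moduli extends. Take algebraic local coordinates centred at the limit point, and pass to a local ramified cover. We obtain a chart mapping to the plumbing polydisc of Σ, on which each t_e is a unit times a monomial. So the marking over the sector differs from ours by a constant multitwist, which we absorb.

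The chart coordinates of our point are nonzero, by minimality of Z. They lie in **k**_ℂ, because u° does. Therefore

$$y_*=o(L). \tag{7.1}$$

Let J be the ideal of rational combinations of paths in a fibre of 𝒳 that act as zero on all V_α. Let U_n(x,x′) be the span of the paths from x to x′, modulo Jⁿ. It is a local system of finite rank on 𝒳×_Z𝒳, with a lattice spanned by paths. The following is a family version of Hain's Hodge theory of relative completions [Ha].

**Lemma 7.1.** *U_n is an admissible variation of mixed Hodge structure, and units and composition are morphisms. For n≥r, the action U_n(x,x′)→Hom(V°_x,V°_{x′}) preserves F.*

*Proof.* The complexification of U₁ is ⊕Hom(V_{α,x},V_{α,x′}). It is a VHS of weight 0, and it is compatible with complex conjugation by (H1). It is polarized by the rational form tr(ab^†), where † reverses paths.

Given U_n, put 𝕂_z=U₁(z,x′)⊗U_n(x,z). The units give maps U₁(x,x′)→𝕂_x and U_n(x,x′)→𝕂_{x′}. We claim that

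$$U_{n+1}(x,x')=H_1\operatorname{Cone}\big(U_1(x,x')\oplus U_n(x,x')\to C_\bullet(\Sigma;\mathbb K)\big). \tag{7.2}$$

A path γ defines a relative cycle: the chain γ, with coefficient at z equal to (γ after z)⊗(γ before z). The long exact sequence of the cone has left term H₁(Σ;𝕂)=Tor₁(U₁,U_n)=Jⁿ/J^{n+1}. Its right term is the kernel of U₁⊕U_n→H₀(Σ;𝕂)=U₁, which is U_n. This proves the claim.

The construction (7.2) takes place in mixed Hodge modules, using the Gysin maps of the two sections and direct image with compact support. So U_{n+1} is admissible, with weights at most 0 [Sa]. On each fibre, the Hodge filtration of its dual comes from the cone of the logarithmic de Rham complex of 𝕂*. Evaluation on a constant path respects that filtration, so the unit is a morphism.

Evaluation at the unit is a bijective morphism from the space of flat maps U_n(x′,·)→U_n(x,·) to U_n(x,x′). Its inverse is a morphism, and hence so is composition.

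For the last assertion, induct on the length of the composition series. Write 0→V′→V°→V″→0 with V′ irreducible. By Proposition 6.1, the Deligne extensions have a smooth splitting compatible with F. The off-diagonal part β of the connection is then a logarithmic form in F⁰.

Transport along γ has diagonal blocks given by the actions on V′ and V″. Up to sign, its remaining block is

∫_γ (transport in V′)∘β∘(transport in V″).

Together these blocks are the pairing of (7.2) with a relative de Rham cocycle. That cocycle lies in F⁰ by induction. ∎

Take n=r+1, and specialize the endpoints to punctures e,e′ using the plumbing coordinates. This gives admissible variations P_{ee′} on the chart. Denote their (relative) weight filtration by M. Put

P=⊕P_{ee′}, P̄=P/J, G=gr^M P.

We record the structure we need, complexifying where necessary.

* **(P1)** P is an algebra in mixed Hodge structures. The idempotents 1_e are Hodge classes. The monodromy logarithm N=ΣN_e is a Hodge class of type (−1,−1). Deligne's splitting identifies P with G as algebras, preserving N and the 1_e. The variation G is defined on all of Z. By (H1), flat maps between its tensor constructions have constant norm.
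* **(P2)** On P̄, the filtration M is the monodromy filtration of ad N₀, where N₀ is the image of N.
* **(P3)** By (7.2) with n=1,
$$J/J^2=H_1(\Sigma;\mathbb K)=\bigoplus V_{\alpha,e'}\otimes H_1(\Sigma;V_\alpha^*\otimes V_\beta)\otimes V_{\beta,e}^*.$$
The middle factors have weights at most −1. Their parts of weight at most −2 are spanned by cycles supported at the punctures. Let E be the quotient of J/J² by these cycles. For interior endpoints, E is the image of H¹_c(𝕂)(1) in H¹(𝕂)(1). It is pure of weight −1, and its Hodge norm is the L² norm of harmonic forms [Z].

## 8. The size of the action

Let x_e be the point ζ=iL of the cusp e, and let φ be L-admissible. Transport along the cusps gives an action a of P on ⊕_e V_{φ,x_e}. Its image is A=⊕A_{x_ex_{e′}}.

**Proposition 8.1.** *Every g∈G_w has a lift p∈M_wP with ‖a(p)‖_φ≲L^{w/2}‖g‖.*

*Proof.* Give P̄ and E their Hodge norms at the points x_e. By (H2) and (7.1), the induced norms on gr_w P̄ and gr_w E are respectively

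$$\asymp L^{w/2}\|\cdot\|\qquad\text{and}\qquad\asymp L^{(w+1)/2}\|\cdot\|. \tag{8.1}$$

Multiplication by (LN₀)^k on P̄ is bounded. By strictness, its associated graded has the same rank. By (8.1) and (P1), the nonzero singular values of that graded map are ≍1. So LN₀ is stable on every V_α.

Choose an sl₂-triple (N₀,Y,N₀⁺) in P̄ that commutes with the 1_e, with [Y,N₀]=−2N₀, and with LN₀, Y and N₀⁺/L bounded.

**Step 1: normal splittings.** A *splitting* is an algebra section s of P→P̄, or of A→P̄, that fixes the 1_e. It makes the algebra and its ideals into sl₂-modules. Following an idea of Deligne, call s *normal* if ν=N−sN₀ commutes with sN₀⁺.

Any splitting can be normalized. Suppose s is normal modulo J^l. Write

ν=ν′+[sN₀,u], with ν′∈ker ad(sN₀⁺) and u∈im ad(sN₀⁺).

Then u∈J^l, and Ad(1−u)s is normal modulo J^{l+1}. The element u is obtained from ν by a universal polynomial of weight 2 in the adjoint triple. Hence this procedure has three properties:

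* it preserves M-filtered splittings;
* it does not change s modulo an ideal in whose quotient s is already normal;
* it preserves bounded splittings of A, because ‖LN‖_φ≲1 by Lemma 4.1.

Filtered splittings of P exist, by (P1) and the graded Wedderburn theorem. For any such s, (P3) gives:

$$\text{an element of }J\text{ with }\operatorname{ad}(sY)\text{-eigenvalue }l\text{ lies in }M_{l-1}. \tag{8.2}$$

We claim that *every* normal splitting s′ of P is filtered. Suppose that a filtered normal s agrees with s′ modulo J^l. By Malcev's theorem, s′≡Ad(1+u)s modulo J^{l+1}, for some u∈J^l commuting with the 1_e.

Modulo J^{l+1}, normality of both splittings puts [sN₀,u] in ker ad(sN₀⁺), so it is zero. We may therefore take u∈ker ad(sN₀). Its eigenvalues are then nonpositive, so u∈M_{−1} by (8.2). Normalizing Ad(1+u)s gives a filtered normal splitting that agrees with s′ modulo J^{l+1}. The claim follows by induction.

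Run the same argument for graded splittings of G. There u must have weight 0, so it vanishes. Thus G has a unique normal graded splitting s̄, which is consequently flat over Z.

Grade G=⊕_{d≥0}G^d by the eigenvalue of ad(s̄Y) minus the weight. Then G⁰ is the image of s̄, and G¹≅gr^M E.

The algebra G is generated by G⁰, G¹ and N. Indeed, modulo J² and the ideal generated by ν, we have N=s̄N₀. In that quotient the extension of P̄ splits near each puncture, so the puncture cycles of (P3) map to zero.

Thus finitely many words in these generators give a flat graded surjection onto G. By (H1), it has a bounded right inverse. The desired estimate is multiplicative, so it suffices to prove it for the generators.

**Step 2: N and G⁰.** For N, use Lemma 4.1(1).

By Lemma 4.2 and Proposition 6.1, bounded matrix units of P̄ have bounded lifts to A. The usual polynomial formulas for lifting matrix units through a nilpotent ideal give a bounded splitting of A. Normalize it, lift it to a splitting of P, and normalize again.

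We obtain a normal splitting s of P such that a∘s is bounded. By Step 1, s is filtered and induces s̄. With (8.1), this proves the estimate on G⁰.

**Step 3: G¹.** We first show that every ε∈E has a lift p∈J with

$$\|a(p)\|_\varphi\lesssim L^{-1/2}\|\varepsilon\|. \tag{8.3}$$

Represent ε by its harmonic form ξ on Σ°. On each cylinder L/2≤y≤L, the form ξ is exact. We claim that it has a primitive of L² norm O(L‖ξ‖).

In a suitable frame on the cylinder, the metric is uniformly equivalent to a constant one, and the connection is d−N d(Re ζ). Expand in Fourier series around the circle. For the nonzero modes the claim is immediate. For the zero mode, the nonzero singular values of N are ≍1/L by stability, which controls the component orthogonal to ker N. The one-dimensional Poincaré inequality controls the component in ker N.

Cutting off these primitives gives a closed form ξ′ supported in Σ(L). It represents a lift of ε to H¹_c(𝕂)=J/J², and ‖ξ′‖≲‖ε‖.

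The image of this lift in I/I² is given by the connecting map of

0→I/I²→A/I²→Ā→0,

viewed as a sequence of local systems in the terminal point z. Explicitly, it is ±∫β∧ξ′, where β is the second fundamental form of this sequence and Ā_{zx′} acts on I/I² by multiplication. That multiplication is bounded, by Lemma 4.2 and Proposition 6.1. Lemma 4.1(2) gives ‖β‖_{L²}≲L^{−1/2}. Cauchy–Schwarz and the equality a(J²)=I² now prove (8.3).

Finally, let g∈G¹ have weight w and norm 1. By (8.1), its class has a lift ε∈M_wE of norm O(L^{(w+1)/2}). Take p as in (8.3), and replace it by its component of ad(sY)-eigenvalue w+1.

Since a(sY) is bounded, we still have ‖a(p)‖_φ≲L^{w/2}. By (8.2), p∈M_w. Its class in G_w lies in G¹ and has the same image in gr_w E as g. So that class is g. ∎

## 9. Completion of the induction

Let Σ′ be a (j+1)-cluster. It consists of j-clusters joined by necks of length ≍L. Fix a base cusp of one of those j-clusters.

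A *route* is a finite closed sequence of passages through j-clusters, each from a cusp e_l to a cusp e′_l, beginning and ending at the base cusp. We require that e′_l and e_{l+1} either coincide or are the two ends of a joining neck. To a route we attach

$$\mathcal P=\bigotimes_l P_{e_le'_l}.$$

Concatenation of paths, followed by the trace on V, defines an *integral* vector f∈𝒫*.

At each crossing of a neck e, twist the Hodge filtration of the adjacent factor by e^{τ_eN_e}. By (P1), 𝒫 becomes a fixed admissible variation on the product of the charts of §7 and the punctured discs of the t_e. Its graded pieces do not depend on these t_e. Let b be the point given by the curves Σ° and the numbers τ_e°.

**Lemma 9.1.** *The vector f is constant, and it is a Hodge class at b.*

*Proof.* In the bases of §5, the matrix g_e of transport across a joining neck is polynomial. Lemma 2.2 shows that the flags at the two ends of the neck satisfy F_{e′}=g_e e^{τ_eN_e}F_e up to negligible error. After applying x↦x°, this equation is exact. Lemma 7.1 then gives f°∈F⁰𝒫* at b. The vector f° is real, and f−f° is negligible.

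Assume f≠0. Let w be minimal such that f does not vanish on M_w𝒫. Let v∈(gr_w𝒫)* be the induced nonzero integral vector. It lies in a pure variation of weight −w, and it is negligibly close to F⁰.

Apply Proposition 8.1 with φ=0 to an orthonormal basis of pure tensors, and use Lemma 4.1(1) on the necks. We get

$$\|v\|^2\lesssim L^{w}.$$

Lemma 2.4 gives w≤0 and

$$\|v\|^2\gtrsim y_*^{\,w}.$$

Here y_* involves only the charts of §7, so y_*=o(L) by (7.1). The two inequalities force w=0.

Thus v has bounded Hodge norm, and by (H3) it is constant. In particular v°=v. The vector f° is a real Hodge class with graded part v, so it is the image of v under the sl₂-splitting. By (H4) it is bounded. Hence the integral vector f is constant, and f=f°. ∎

**Proof of (B) for Σ′.** Choose finitely many loops whose traces determine the character χ. Each follows a route, so χ is constant by Lemma 9.1.

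Take the direct sum of the corresponding 𝒫 and f. The subset of a sector where f is a Hodge class is definable in ℝ_{an,exp}, so it has finitely many irreducible components. The points (b,f) therefore lie in a single component of the locus of Hodge classes.

By (H5) and resolution of singularities, these points lift to a chart over which f is monodromy invariant, and whose map to the plumbing polydisc of Σ′ extends holomorphically across the boundary. On this chart, for every neck e of Σ′,

t_e = unit · ∏_l q_l^{m_{el}}.

The loop around q_l=0 acts by the multitwist m_l=(m_{el})_e. It fixes f, and hence the chosen traces. So m_l∈K(χ). Taking logarithms gives τ°∈K(χ)+O(1), and the same holds for τ.

**Proof of (R) for Σ′.** Base the routes at the given cusp. Since χ is constant, there is a finite direct sum 𝒫 of route spaces that surjects onto the semisimple algebra Ā_{xx} of Σ′.

The bilinear form f_k(p,p′)=tr(N^k a(p)a(p′)) on 𝒫 has rank d=dim N^kĀ_{xx}. By Lemma 9.1 for concatenated routes, it is a constant morphism 𝒫⊗𝒫→ℚ(−k) at b.

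By strictness, gr f_k also has rank d. Its nonzero singular values in the Hodge norms are constant, because the Hodge adjoint of a morphism equals its adjoint for the flat polarizations.

Choose homogeneous singular vectors for gr f_k on both sides. Lift them using Proposition 8.1, and multiply each lift of weight w by L^{−w/2}. Their images a_μ, b_ν are bounded for ‖·‖_φ, by Lemma 4.1(1).

The matrix tr((LN)^k a_μb_ν) is block triangular by weight. Its diagonal blocks are diagonal, with the nonzero singular values as entries. This proves (R) and completes the proof of Proposition 3.2. ∎

## 10. Algebraicity

**Proof of Theorem 3.1.** Apply (B) with j=m. Every point of the Deligne–Mumford compactification has a plumbing neighbourhood in which only finitely many marked characters χ occur, and in which τ stays at bounded distance from K(χ) whenever χ occurs. Otherwise a sequence would contradict (B). Finitely many such neighbourhoods cover the compactification.

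*The locus of each χ is closed analytic.* We may treat each irreducible factor separately. The degrees of its Hodge bundles are bounded, by (3.1). Consider Griffiths transverse flags of subsheaves of the Deligne extension, with given ranks and degrees. They form a relative Quot space, proper over Teichmüller space.

The flags that define a VHS form an open subset, by Lemma 2.3. This subset is also closed. Along a convergent sequence, the normalized Hodge metrics converge by (3.1) and irreducibility, so the limit is a VHS. Its Hodge bundles contain the limit subsheaves. By Lemma 2.1 and dominated convergence they have the same total degree, so they equal those subsheaves. Now apply Remmert's proper mapping theorem.

*The locus of each χ is definable in ℝ_{an,exp}.* On this locus, ρ^τ is conjugate to some η in a fixed compact subset of ℛ. The Hodge bundles have bounded degree, so after twisting they are generated by subspaces of H⁰(𝒱_{u,η}(ℓD)), for a fixed ℓ. All these data are restricted analytic. The flat frames involve, in addition, only polynomials in the logarithms τ and ζ on sectors.

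So the existence of a Griffiths transverse filtration, polarized at every point by a ρ-invariant Hermitian form, is a definable condition on u.

Choose an integer modulo which the characters in each neighbourhood remain distinct. Reduction of characters embeds 𝒩_{g,n} as a closed, definable analytic subset of a finite étale cover of 𝓜. It is algebraic by the definable Chow theorem [PS]. ∎

**Proof of Theorem A.** We may assume that the fibres have positive dimension. An analytic S-morphism between varieties finite over S is algebraic. So the algebraic structure we seek is unique, and we may work étale locally on S.

Choose a relative complete intersection curve in X, transverse to the boundary. Remove sections if necessary to make it hyperbolic. Its fundamental group surjects onto that of X_s. Pass to the cover C′→S defined by the intersection of the kernels of all homomorphisms to GL_r(ℤ/3). This family gives a map S→𝓜.

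Every integral local system on X_s has level three on C′_s. It underlies a VHS exactly when its pullback does. This follows from (H6), from extension across punctures with trivial monodromy, and from (H1) applied to direct images under finite covers.

Only finitely many semisimple local systems have a given pullback, since all of them are summands of one induced representation. Hence NL_r(X/S) is a finite covering of a union of connected components of S×_𝓜𝒩_{g,n}. By Theorem 3.1 and the Riemann existence theorem, it is algebraic and finite over S.

Now let X→S be projective. The maps to the two moduli spaces are analytic [Si, Thm. 12.1]. Take a smooth dense Artin neighbourhood Z in an irreducible component of NL_r. The class of the local system is fixed by π₁(Z). By (H6), after a finite étale cover of Z it extends to a VHS on X×_S Z.

The flat bundle and Hodge filtration of this VHS are algebraic, by Deligne's extension and Schmid's theorem. So both maps are algebraic on a dense open set. Their graphs are the closures of algebraic graphs, and hence the maps are algebraic everywhere. ∎

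**Proof of Theorem B and Corollary C.** Stratify S so that the family is good over each stratum. Over each stratum, NL_r has finitely many connected components, and each component lies in one π₁(S)-orbit of characters. By the Jordan–Zassenhaus theorem, a semisimple representation has finitely many integral forms. This proves Theorem B.

Corollary C(1) is the case of the universal curve, since a finite morphism has fibres of bounded size.

For C(2), the local systems of rank less than 2√(g+1) with infinite monodromy form a union of connected components of the loci NL_r. Their image in 𝓜_{g,n} is Zariski closed by Theorem A. It is a proper subset by [LL]. ∎
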